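# Finite-time blow-up from small data for the unforced surface quasi-geostrophic equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kiselev and Nazarov showed that small solutions of the inviscid SQG equation on the torus can become arbitrarily large. We show that small classical solutions can blow up in finite time, with no force and no boundary. The data are small in a subcritical space where the equation is locally well posed. They are smooth away from one point, and their gradient has modulus of continuity $\exp(-|\log r|^\gamma)$.

## 1. Introduction

On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ consider
$$\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\mathcal R\theta:=\nabla^\perp(-\Delta)^{-1/2}\theta,\qquad \nabla^\perp=(-\partial_2,\partial_1).\tag{1}$$
The sign convention of [KN] is obtained by $\theta\mapsto-\theta$. Write $a_\theta=\|\nabla\theta\|_\infty+\|\nabla\mathcal R\theta\|_\infty$.

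### Previous results

Kiselev and Nazarov [KN] proved that for $s\ge11$ and every $A$ there is a solution with $\|\theta_0\|_{H^s}\le1$ whose $H^s$ norm reaches $A$. The datum and the time depend on $A$.

He and Kiselev [HK] found smooth data with $\sup_{t\le T}\|\nabla^2\theta\|_\infty\ge e^{cT}$ for all $T$, and noted that the same holds for $C^{1,\alpha}$ norms. Drivas, Elgindi and Jeong [DEJ] obtained unbounded growth of the gradient. These results allow blow-up as an alternative but do not prove it.

Singularities are known in modified settings:

- for infinite-energy solutions [CC];
- for generalized SQG equations with smoother velocity on the half-plane [Zl];
- for *forced* generalized SQG equations with more singular velocity, SQG itself being excluded [CDLM].

Instantaneous loss of regularity is known in spaces where (1) is ill posed [CM, JK]. Elgindi and Jeong [EJ] proved a conditional blow-up result in a class of Lipschitz solutions. To my knowledge, blow-up for (1) on $\mathbb T^2$, or on $\mathbb R^2$ with finite energy, was not known in any local well-posedness class. It is listed as a major open problem in [CDLM].

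### The result

Let $\Delta_j$, $j\ge0$, be the Littlewood–Paley projections. For $0<\gamma<1$ put
$$\|\theta\|_{\mathcal X_\gamma}=\sum_{j\ge0}2^je^{j^\gamma}\|\Delta_j\theta\|_\infty .$$
Then $C^{1,\alpha}\subset\mathcal X_\gamma\subset B^1_{\infty,1}\subset C^1$, and $\mathcal R$ is bounded on $\mathcal X_\gamma$. For $\theta\in\mathcal X_\gamma$, both $\nabla\theta$ and $\nabla u$ have modulus of continuity $C\exp(-|\log r|^\gamma)$.

The usual commutator bound
$$\|[\Delta_j,u\cdot\nabla]\theta\|_\infty\lesssim a_\theta\sum_{i\ge j-4}\|\Delta_i\theta\|_\infty$$
gives $\frac d{dt}\|\theta\|_{\mathcal X_\gamma}\lesssim\|\theta\|_{\mathcal X_\gamma}^2$. So the standard local theory applies in $\mathcal X_\gamma$, and data of norm $\varepsilon$ have lifespan at least $c/\varepsilon$.

**Theorem 1.** There are absolute constants $\gamma\in(0,1)$ and $C$ with the following property. For every $\varepsilon\in(0,1)$ there are $0<T\le C/\varepsilon$ and a classical solution $\theta\in C([0,T);\mathcal X_\gamma)$ of (1) such that $\theta_0\in C^\infty(\mathbb T^2\setminus\{0\})$,
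$$\|\theta_0\|_{\mathcal X_\gamma}\le\varepsilon,\qquad\text{and}\qquad\int_0^T\|\nabla\theta(t)\|_\infty\,dt=\infty .$$
It is the only Lipschitz solution with this datum. One can instead arrange that $\|\theta_0-\sin x_1\sin x_2\|_{\mathcal X_\gamma}\le\varepsilon$ and $T\le C\log(2/\varepsilon)$.

**Corollary 2.** There is a fixed $T<\infty$ such that, for every $A$, some $C^\infty$ solution with $\|\theta_0\|_{\mathcal X_\gamma}\le1$ satisfies $\|\nabla\theta(t)\|_\infty\ge A$ at a time $t\le T$.

Compared with [KN], one datum works for all $A$, the time is bounded, and the $C^1$ norm itself diverges. Smallness is measured in $\mathcal X_\gamma$, which is weaker than $H^s$ for $s>2$. I do not prove blow-up from $C^{1,\alpha}$, $H^s$ ($s>2$) or $C^\infty$ data.

### Method and credits

Suppose the flow stretches strongly at the origin. We insert there a tiny patch of a periodic shear with very small gradient. The stretching makes this gradient large and carries the shear slowly through a stability threshold. A weakly unstable wave, with growth rate $\lambda\ll1$ in the units of the shear, then grows to amplitude $\delta=\lambda^{3/2}$.

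The profile is *constant near its critical layers*, and this keeps the wave under control up to that amplitude. The wave makes the origin hyperbolic, with rate $\sqrt\delta$, for a time $1/\lambda$. The resulting stretching $\exp(c\lambda^{-1/4})$ is far larger than the one we started with, so we can iterate.

A cascade of filament instabilities was observed numerically by Scott and Dritschel [SD]. Building singularities from layers at separated scales is the program of Córdoba and Martínez-Zoroa; see [CMZ, CDLM]. Iterations of exact unforced solutions with all seeds present at time zero appear in [O, Zh]. We also use Arnold's energy–Casimir form, the Tollmien–Lin perturbation of a neutral mode (see [L]), and Grenier's high-order approximate solutions [G].

We use the following standard facts, for (1) and for equation (3) below. Smooth data have smooth local solutions, which depend smoothly on parameters. They continue while the gradients of the scalar and of the velocity stay bounded. For (1),
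$$\|\theta(t)\|_{H^{10}}\le C\|\theta_0\|_{H^{10}}\exp\Big(C\int_0^ta_\theta\Big).\tag{2}$$

## 2. Reduction to one inductive step

If $\theta$ is even, meaning $\theta(-x)=\theta(x)$, then $u(t,0)=\nabla\theta(t,0)=0$. Put $A(t)=\nabla u(t,0)$, and define $M_\theta(t)\in SL_2(\mathbb R)$ by $M_\theta'=AM_\theta$, $M_\theta(0)=\mathrm{Id}$. Matrices carry the operator norm.

Call $(\theta,T)$ **$(B,H)$-admissible** if $T\le1$, $H\ge4$, and $\theta$ is a smooth even solution on $[0,T]$ with
$$a_\theta(t)\le B,\qquad\|\theta(t)\|_{H^{10}}\le e^B,\qquad\|M_\theta(T)\|\ge e^H .$$

**Proposition 3.** There are absolute constants $q\ge100$, $B_*$ and $C$ such that the following holds. Let $(\theta,T)$ be $(B,H)$-admissible with $B\ge B_*$, and set $\rho=B^q$, $r=\exp(-4\rho^{33})$. Then there are a $(B^{34q},B)$-admissible pair $(\theta^+,T^+)$ with $T^+\le T$ and a continuous function $g>0$ such that, on $[0,T^+]$, with $\vartheta=\theta^+-\theta$:

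- **(a)** $g(t)\le\rho e^{-H/2}\exp\int_0^ta_\theta$;
- **(b)** $\|\vartheta(t)\|_\infty\le Cr$ and $a_\vartheta(t)\le Cg(t)$;
- **(c)** $|\theta^+(t,x)-\theta^+(t,0)|\ge3r/2$ for some $x$ with $|x|=\pi r/g(t)$;
- **(d)** $\vartheta(0)$ is supported in $\{|x|\le r^{1/2}\}$.

**Proof of Theorem 1 and Corollary 2.** Let $L$ be large. The steady solution $\theta^{(0)}=L\sin x_1\sin x_2$, with $T_0=1$, is admissible for $B_0=10L$ and $H_0=L/\sqrt2$. Put $q_1=34q$. Proposition 3 produces $(\theta^{(n)},T_n)$, $\vartheta_n$, $g_n$ and $r_n$, with
$$B_{n+1}=B_n^{q_1},\qquad H_{n+1}=B_n.$$
In particular $H_n\ge B_n^{1/q_1}$ for all $n$.

*A common time interval.* Set $\epsilon_n=B_n^qe^{-H_n/2}$ and $\Sigma_n(t)=\int_0^ta_{\theta^{(n)}}$. By (a) and (b),
$$|\Sigma_{n+1}-\Sigma_n|\le C\epsilon_ne^{\Sigma_n}\quad\text{on }[0,T_{n+1}].$$
For large $L$ we have $\sum_nC\epsilon_ne^{H_n/4+1}\le1$. Admissibility gives $\Sigma_n(T_n)\ge H_n$, so we can define $s_n<T_n$ by $\Sigma_n(s_n)=H_n/4$.

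Induction on $j\ge n$ gives $\Sigma_j\le H_n/4+1$ on $[0,\min(s_n,T_j)]$. Since $\Sigma_j(T_j)\ge H_j$, this forces $T_j>s_n$. It also gives $s_{n+1}>s_n$. Let $T=\lim s_n\le1$.

*Convergence.* On $[0,s_n]$, for $j\ge n$, we have $\|\vartheta_j\|_{C^1}\le C_n\epsilon_j$ and $\|\vartheta_j\|_{C^2}\lesssim e^{B_{j+1}}$. Take $\gamma=1/(2q_1^2)$ and split the sum defining the norm at index $4B_{j+1}$. This gives
$$\|\vartheta_j\|_{\mathcal X_\gamma}\lesssim C_n\epsilon_jB_{j+1}e^{(4B_{j+1})^\gamma}+e^{-B_{j+1}}\lesssim C_ne^{-H_j/4},$$
because $(4B_{j+1})^\gamma\le4H_j^{1/2}$. Hence $\theta^{(j)}$ converges in $C([0,s_n];\mathcal X_\gamma)$, for every $n$, to a classical solution $\theta$.

At $t=0$ the constant $C_n$ can be taken absolute, so $\|\theta_0-\theta^{(0)}\|_{\mathcal X_\gamma}\lesssim e^{-H_0/4}$. By (d), $\theta_0$ is smooth away from $0$. Uniqueness follows from the estimate $\frac d{dt}\|\theta-\tilde\theta\|_2\le\|\nabla\theta\|_\infty\|\theta-\tilde\theta\|_2$.

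*Blow-up.* We have $\|\theta-\theta^{(j+1)}\|_\infty\lesssim r_{j+1}\ll r_j$. So (c) gives $\|\nabla\theta(t)\|_\infty\ge g_j(t)/\pi$ for all $j$ and all $t<T$. Therefore
$$\frac{H_n}4=\Sigma_n(s_n)\le B_0+C\sum_{j<n}\int_0^{s_n}g_j\le B_0+Cn\int_0^T\|\nabla\theta\|_\infty .$$
Since $H_n/n\to\infty$, the last integral is infinite.

Finally use the symmetry $\theta\mapsto c\,\theta(ct,x)$. Fixing $L$ and taking $c$ proportional to $\varepsilon$ gives the first assertion. Taking $L=C\log(2/\varepsilon)$ and $c=1/L$ gives the second. The rescaled $\theta^{(n)}$ prove Corollary 2. ∎

The rest of the paper proves Proposition 3.

## 3. A shear near its stability threshold

### 3.1. The cell equation

Use coordinates $z=(X,Y)$ on $\mathbb T^2$. For $p=(k,\beta)$ with $k>0$, let $G_p$ multiply $e^{i(nX+n'Y)}$ by $(k^2n^2+(n'+\beta n)^2)^{-1/2}$ and annihilate constants. Let $G_{p,n}$ be its action on the $n$-th mode in $X$. The *cell equation* is
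$$\partial_\tau\Theta+\nabla^\perp\psi\cdot\nabla\Theta=0,\qquad\psi=G_{p(\tau)}\Theta.\tag{3}$$
A dot denotes $\partial_\tau$.

Fix a smooth, even, mean-zero function $F(Y)$ that is nonincreasing on $[0,\pi]$, equals $1$ on $[0,\pi/3]$, and equals $-1$ on $[2\pi/3,\pi]$. It is a steady solution of (3), with stream function $\psi_0=|\partial_Y|^{-1}F$ and velocity $(U,0)$, where
$$U(Y)=-\psi_0'(Y)=\frac1\pi\int_0^\pi(-F'(b))\log\left|\frac{\sin\frac{Y+b}2}{\sin\frac{Y-b}2}\right|db .$$
Thus $U$ is odd, $U>0$ on $(0,\pi)$, and $U'(0)>0$. The function $V=-F'/U$ is smooth, even and nonnegative. It is supported in the interior of $I=\{\pi/4\le|Y|\le3\pi/4\}$, and $|U|\ge c$ on $I$.

We describe perturbations by the displacement of level curves. Let $\Omega=\mathbb T\times I$. Let $\mathcal H$ be the space of smooth real functions $h(X,b)$ on $\Omega$ that have zero mean in $X$ for each $b$ and satisfy $h(-X,-b)=-h(X,b)$.

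For $h\in\mathcal H$ small in $C^1$, put $\Gamma_h(X,b)=(X,b+h(X,b))$. Define $\Theta[h]$ by $\Theta[h]\circ\Gamma_h=F(b)$, and by $\Theta[h]=F$ outside $\Gamma_h(\Omega)$. This function is smooth and even, and has mean zero.

Transporting the curves $Y=b+h(X,b)$ shows that a solution of (3) of the form $\Theta[h]$ keeps this form while $h$ stays small in $C^1$, and that
$$\dot h=\partial_X\Psi_p(h),\qquad\Psi_p(h):=(G_p\Theta[h])\circ\Gamma_h.\tag{4}$$
This equation preserves $\mathcal H$. The map $(p,h)\mapsto\Psi_p(h)$ commutes with translations in $X$. By the chain rule it is smooth if one allows a finite loss of derivatives at each order.

Its first derivative is
$$\Psi_p'(h)w=(\psi_Y\circ\Gamma_h)\,w+(G_pf_w)\circ\Gamma_h,\qquad f_w\circ\Gamma_h=-\frac{F'w}{1+h_b},$$
where $\psi=G_p\Theta[h]$ and $f_w=0$ outside $\Gamma_h(\Omega)$. Suppose $K\ge2$, that $k,k^{-1},|\beta|\le K$, and that $h,w$ are small in $C^6$. Differentiating once more gives
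$$\|\Psi_p(h+w)-\Psi_p(h)-\Psi_p'(h)w\|_{H^1}\le K^C\|w\|_{C^6}^2.\tag{5}$$
The linearization of (4) at $0$ is $\mathcal L_0w=\partial_X(-Uw+G_p(UVw))$.

Define $\langle w,w'\rangle_*=\int_\Omega VU^2ww'$, with seminorm $\|\cdot\|_*$, and
$$Q_{p,h}(w,w')=\int_\Omega F'w\,\Psi_p'(h)w'=\int_\Omega F'\,(\psi_Y\circ\Gamma_h)\,ww'-\int_{\mathbb T^2}f_wG_pf_{w'} .$$
This form is symmetric. Since $F'$ does not depend on $X$,
$$Q_{p,h}\big(w,\partial_X\Psi_p'(h)w\big)=0.\tag{6}$$

For $p$ in a compact subset of $\{k>0\}$ and $h$ small in $C^6$, we have
$$\|\Psi_p'(h)w\|_*+\|(G_pf_w)\circ\Gamma_h\|_{H^1}\lesssim\|w\|_*.\tag{7}$$
If $p$ and $h$ vary while $w$ is fixed, then
$$|\dot Q_{p,h}(w,w)|\lesssim(|\dot p|+\|\dot h\|_{C^3})\|w\|_*^2.\tag{8}$$
Both estimates follow from $\|f_w\|_2\lesssim\|w\|_*$ and the $L^2$ boundedness of $\nabla G_p$. For (8), note that $\dot f_w=-\partial_Y((\dot h\circ\Gamma_h^{-1})f_w)$ and integrate by parts.

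### 3.2. The threshold

**Lemma 4.** There are $p_c=(k_c,0)$ and a smooth even function $\phi(Y)>0$ with $G_{p_c,1}(V\phi)=\phi$ for which the following hold. Put $h_*=-\cos X\,\phi(b)/U(b)$.

**(i)** If $w\in\mathcal H$ and $\langle w,h_*\rangle_*=0$, then $Q_{p_c,0}(w,w)\gtrsim\|w\|_*^2$. For $k>k_c$, all $\beta$ and all $w\in\mathcal H$,
$$c\min(1,k-k_c)\|w\|_*^2\le Q_{p,0}(w,w)\le\|w\|_*^2 .$$

**(ii)** Fix an integer $J$. Suppose $d=k_c-k>0$ is sufficiently small and $|\beta|\le d^{2/3}$. Then $\mathcal L_0h_1=\lambda h_1$ for some $\lambda(p)\asymp\sqrt d$ and $h_1(p)\in\mathcal H$. In every $C^l$,
$$h_1=h_*+O(\lambda),\qquad|\nabla_p\lambda|+\|\nabla_ph_1\|\lesssim\lambda^{-1}.$$
For $2\le j\le J$ and $1\le|n|\le J$, the operator $j\lambda-\mathcal L_0$ is invertible on the $n$-th mode. On every $H^l(I)$ its inverse is $O(\lambda^{-2})$ if $|n|=1$, and $O(1)$ if $|n|\ge2$.

**Proof.** (i) By Poisson summation, for $n\ne0$ the kernel of $G_{p,n}$ is the periodization of $\pi^{-1}e^{-i\beta nY}\mathsf K_0(k|nY|)$, where $\mathsf K_0>0$ is the modified Bessel function.

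Let $\mu_0(k)$ be the norm of the compact nonnegative operator $\sqrt V\,G_{(k,0),1}\sqrt V$ on $L^2(I)$. By the Perron–Frobenius theorem, $\mu_0(k)$ is a simple eigenvalue with an even nonnegative eigenfunction. Comparing kernels gives
$$\|\sqrt V\,G_{p,n}\sqrt V\|\le\mu_0(k|n|).\tag{9}$$
From the symbol we see that $\mu_0'<0$, $\mu_0(0+)=\infty$ and $\mu_0(\infty)=0$. Define $k_c$ by $\mu_0(k_c)=1$. Let $\mathcal T_0$ be the operator at $k_c$, let $v_0$ be its normalized top eigenfunction, and put $\phi=G_{p_c,1}(\sqrt Vv_0)$. Then $\sqrt V\phi=v_0$.

With $v=\sqrt VUw$ we have
$$Q_{p,0}(w,w)=\|v\|_2^2-\langle\sqrt VG_p\sqrt Vv,v\rangle.$$
At $p_c$ the null space is spanned by $v_0\cos X$ and $v_0\sin X$. The symmetry in $\mathcal H$ makes $v$ orthogonal to the second function. So (i) follows from (9) and the spectral gap.

(ii) On the $n$-th mode, the equation $(\lambda-\mathcal L_0)w=f$ is equivalent to
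$$w=\frac{\varphi+f/(in)}{U-i\lambda/n},\qquad\varphi=G_{p,n}(UVw).\tag{10}$$
Solving it amounts to inverting $1-\mathcal T_n(\lambda,p)$ for the unknown $\sqrt V\varphi$, where
$$\mathcal T_n(\lambda,p)=\sqrt V\,G_{p,n}\sqrt V\,\frac U{U-i\lambda/n}.$$
Since $G_{p,n}$ gains a derivative, (10) upgrades $L^2$ bounds to $H^l(I)$ bounds. For $|n|\ge2$ and real $\lambda$, (9) gives $\|\mathcal T_n\|\le\mu_0(2k)\le1-c$. This settles those modes.

Near $(0,p_c)$, the operator $\mathcal T_1$ has a simple eigenvalue $\mu(\lambda,p)$ near $1$. It is analytic in $(\lambda,p)$, and $\|(1-\mathcal T_1)^{-1}\|\lesssim|1-\mu|^{-1}$. For real $\lambda$, $\mathcal T_1$ commutes with the conjugation $v(Y)\mapsto\overline{v(-Y)}$, so $\mu$ is real. Reflection in $Y$ gives $\mu(\lambda,k,\beta)=\mu(-\lambda,k,-\beta)$.

Expand $U/(U-i\lambda)=1+i\lambda/U-\lambda^2/U^2+\cdots$. The function $v_1=v_0/U$ is odd, hence orthogonal to $v_0$. By second-order perturbation theory, the coefficient of $\lambda^2$ in $\mu(\lambda,p_c)$ is
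$$-\|v_1\|_2^2-\langle\mathcal T_0(1-\mathcal T_0)^{-1}v_1,v_1\rangle=:-c_2<0.$$
With $c_1=-\mu_0'(k_c)>0$, we therefore have
$$\mu=1+c_1d-c_2\lambda^2+O(d^2+|\lambda\beta|+\beta^2+\lambda^4).$$
When $\lambda\asymp\sqrt d$ and $|\beta|\le d^{2/3}$, the error is $o(d)$ and $-\partial_\lambda\mu\asymp\lambda$. Hence $\mu=1$ has a smooth root $\lambda(p)\sim(c_1d/c_2)^{1/2}$ with $|\nabla_p\lambda|\lesssim\lambda^{-1}$. Also $|1-\mu(j\lambda,p)|\gtrsim\lambda^2$ for $2\le j\le J$, which gives the resolvent bound.

Finally, apply the Riesz projection of $\mathcal T_1$ to $v_0$. This gives a solution $\varphi=\phi+O(\lambda)$ of (10) with $n=1$, $f=0$ and $\varphi(-Y)=\overline{\varphi(Y)}$. Take $h_1=-\operatorname{Re}\big(e^{iX}\varphi/(U-i\lambda)\big)$. ∎

### 3.3. An approximate unstable manifold

**Lemma 5.** In the setting of Lemma 4(ii) there is a polynomial $h^a(\delta,p)=\sum_{j=1}^J\delta^jh_j(p)\in\mathcal H$ with the following properties. Put
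$$e=\partial_\delta h^a,\qquad\mathrm{Res}=\partial_X\Psi_p(h^a)-\lambda\delta e .$$
For $0<\delta\le\lambda^{3/2}$, in every $C^l$,
$$h^a=\delta h_*+O(\delta\lambda^{1/2}),\qquad e=h_*+O(\lambda^{1/2}),\qquad\partial_\delta e=O(\lambda^{-1}),$$
$$\|\mathrm{Res}\|+\delta\|\partial_\delta\mathrm{Res}\|\lesssim\delta\lambda^{J/2-1},\qquad\|\nabla_ph^a\|+\delta\|\nabla_pe\|\lesssim\delta\lambda^{-C_J}.$$

**Proof.** For $j\ge2$ solve $(j\lambda-\mathcal L_0)h_j=\partial_XN_j$, where $N_j$ is the coefficient of $\delta^j$ in $\Psi_p(\sum_{i<j}\delta^ih_i)$. By translation invariance, $h_j$ contains only modes with $0<|n|\le j$ and $n\equiv j\pmod2$.

We claim that, in every $C^l$, $h_j=O(\lambda^{1-j})$ for odd $j$ and $h_j=O(\lambda^{2-j})$ for even $j$. By induction, a term of $N_j$ with $\nu\ge2$ factors is $O(\lambda^{\nu-j})$.

- If $j$ is even, the resolvent is bounded, and the claim follows.
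- If $j$ is odd, each quadratic term contains a factor of even index. Thus $N_j=O(\lambda^{3-j})$, and the resolvent costs $\lambda^{-2}$.

So $h^a/\lambda$ is a polynomial in $\delta/\lambda\le\lambda^{1/2}$ with bounded coefficients. This gives the first three bounds. As a function of $\delta/\lambda$, $\mathrm{Res}$ has bounded derivatives, and its Taylor coefficients vanish through order $J$. This gives the residual bound. Differentiating the recursion in $p$ gives the last bound. ∎

### 3.4. High derivatives

The next lemma says that high norms grow only at a small rate $\kappa$, at the price of a polynomial factor on the $L^2$ norm.

**Lemma 6.** There is an absolute constant $C_0$ with the following property. Let $h$ solve (4), where $k,k^{-1},|\beta|\le K$ and $K\ge2$. Suppose $0<\kappa(\tau)\le1$, $|\dot\kappa|\le\kappa^2$ and $K^{C_0}\|h\|_{C^6}\le\kappa$. Then there is a function $\mathcal N(\tau)$ such that
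$$(\kappa/K)^C\|h\|_{H^{200}}^2\le\mathcal N\le(K/\kappa)^C\|h\|_{H^{200}}^2,\qquad|\dot{\mathcal N}|\le C\kappa\mathcal N+(K/\kappa)^C\|h\|_2^2,$$
with $C$ absolute.

**Proof.** Let $l=200$, $f=\Theta[h]-F$, $\mathcal R_p=\nabla^\perp G_p$, $v=\mathcal R_pf$ and $u=(U,0)+v$. The function $f$ has mean zero and is supported inside $\Gamma_h(\Omega)$.

Since $f\circ\Gamma_h=F(b)-F(b+h)$, Moser's estimates give $\|f\|_{H^j}\lesssim\|h\|_{H^j}$ for $j\le l$. Also $\|v\|_{C^4}\lesssim\kappa$ if $C_0$ is large. With $\mathcal D=\partial_\tau+u\cdot\nabla$ we have $\mathcal Df=-v_2F'$.

*Estimate for $f$.* Differentiate this equation $l$ times. The terms with at most one derivative on $u$ form the Lie derivative of the covariant tensor $\nabla^lf$. Hence
$$\operatorname{Lie}_{\mathcal D}\nabla^lf=-(\mathcal R_p\nabla^lf)\cdot\nabla\Theta+\mathrm{rem},\qquad\|\mathrm{rem}\|_2\le K^C\|f\|_{H^{l-1}} .$$
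The remainder is bounded by the tame product estimate, using that $\nabla^2v$ and $\nabla^2f$ are bounded.

On $\Gamma_h(\Omega)$ use the frame $Z_1=\partial_X+h_X\partial_Y$, $Z_2=\kappa\partial_Y$, with $h_X$ evaluated at $\Gamma_h^{-1}$. In the coordinates $(X,b)$ we have $Z_1=\partial_X$ and $\mathcal D=\partial_\tau+u_1\partial_X$. One computes
$$[\mathcal D,Z_1]=-(Z_1u_1)Z_1,$$
$$[\mathcal D,Z_2]=-\kappa(\partial_Yu_1)Z_1+(\dot\kappa/\kappa+h_X\partial_Yu_1-\partial_Yv_2)Z_2 .$$
All these coefficients are $O(\kappa)$.

Let $E_f$ be the sum of the squared $L^2$ norms of the components of $\nabla^lf$ in this frame. Then
$$E_f=\sum_{|\alpha|=|\alpha'|=l}\int g^{\alpha\alpha'}\partial^\alpha f\,\partial^{\alpha'}f\gtrsim\kappa^{2l}\|f\|_{H^l}^2,$$
where $g^{\alpha\alpha'}$ is symmetric and bounded in $C^5$.

Because $\mathcal R_p$ is skew-adjoint, the top-order contribution to $\dot E_f$ is, up to sign,
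$$\sum\int\partial^\alpha f\,[g^{\alpha\alpha'}\nabla\Theta\cdot,\mathcal R_p]\,\partial^{\alpha'}f.$$
The values of the symbol of $\mathcal R_p$ at frequencies $\nu,\nu'$ differ by at most $K^C|\nu-\nu'|/(1+|\nu'|)$. So the commutator maps $H^{-1}$ to $L^2$ with norm at most $K^C$. Interpolation now gives
$$|\dot E_f|\le C\kappa E_f+K^C\|f\|_{H^l}\|f\|_{H^{l-1}}\le C'\kappa E_f+(K/\kappa)^{C'}\|h\|_2^2 .$$

*Estimate for $h$.* Write (4) as $\dot h+\tilde u\,h_X=v_2\circ\Gamma_h$, where $\tilde u=u_1\circ\Gamma_h$. For $|\alpha|=l$,
$$\begin{aligned}(\partial_\tau+\tilde u\partial_X)\partial^\alpha h={}&\big[(\partial_Yv_2)\circ\Gamma_h-h_X(\partial_Yu_1)\circ\Gamma_h-\alpha_1\tilde u_X\big]\partial^\alpha h\\&-\alpha_2\tilde u_b\,\partial_X^{\alpha_1+1}\partial_b^{\alpha_2-1}h+\mathrm{rem}.\end{aligned}$$
By Moser's estimates, $\|\mathrm{rem}\|_2\le K^C(\|f\|_{H^l}+\|h\|_{H^{l-1}})$. The bracket and $\tilde u_X$ are $O(\kappa)$, and $\tilde u_b=O(1)$.

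There is no transport in $b$, so no boundary terms arise. The energy $E_h=\sum_{|\alpha|=l}\kappa^{2\alpha_2}\|\partial^\alpha h\|_2^2$ therefore satisfies
$$|\dot E_h|\le C\kappa E_h+K^CE_h^{1/2}(\|f\|_{H^l}+\|h\|_{H^{l-1}}).$$
Also $|\partial_\tau\|h\|_2^2|\le K^C\|h\|_2^2$. Take $\mathcal N=E_h+\|h\|_2^2+(K/\kappa)^{C_1}E_f$ with $C_1$ large, and interpolate $\|h\|_{H^{l-1}}$. ∎

## 4. Slow passage through the threshold

Let $(\theta,T)$ be $(B,H)$-admissible and let $\rho=B^q$. We will choose absolute constants $n_0$, $J$, $q$ in this order, and then take $B$ large. Implicit constants may depend on $n_0,J,q$, but not on $B$, $H$ or $\theta$.

### 4.1. The moving lattice

First we show that
$$\|A'(t)\|\lesssim B^3.\tag{11}$$
Indeed $A'=-\nabla\mathcal R(u\cdot\nabla\theta)(0)$, and $|u\cdot\nabla\theta|\lesssim B|x|\min(B,e^B|x|)$. The $j$-th dyadic piece of $\nabla\mathcal R$ therefore contributes $O(\min(B^2,Be^B2^{-j}))$. Summing over $j$ gives (11).

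Choose a solution of $\xi'=-A^{\mathsf T}\xi$ such that $g=|\xi|$ satisfies $g(T)\ge e^Hg(0)>0$. Then $|(\log g)'|\le B$ and $|(\log g)''|\lesssim B^3$.

Let $t_*$ be the first time at which $\log(g(t)/g(0))-t=H/2$. Since $H\ge4$, we have $1/B\le t_*\le T-1/B$. Normalize $\xi$ so that $g(t_*)=\rho$. Then
$$g(t)\le\rho e^{t-t_*}\ \ (t\le t_*),\qquad(\log g)'(t_*)\ge1,\qquad g(0)\le\rho e^{-H/2}.$$
The last inequality gives Proposition 3(a).

Let $\eta$ solve the same ODE, and let $N(t)$ be the matrix with rows $\eta,\xi$. Fix $\eta$ by requiring $\eta(t_*)\perp\xi(t_*)$ and $\det N=k_c\rho^2$. The determinant is constant, and $N'=-NA$. Define
$$k=\frac{\det N}{g^2},\qquad\beta=\frac{\eta\cdot\xi}{g^2},\qquad d\tau=gk\,dt.$$
Then $|n\eta+n'\xi|^2=g^2(k^2n^2+(n'+\beta n)^2)$. Consequently $\Theta$ solves (3) if and only if $W(t,y)=\Theta(\tau(t),N(t)y)$ solves
$$\partial_tW+(Ay+\mathcal RW)\cdot\nabla W=0.\tag{12}$$
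Here $\mathcal R$ acts on lattice-periodic functions through its symbol. We use $t$ and $\tau$ interchangeably to label times.

Put $t_0=t_*+B^{-50}$ and $t^\sharp=t_*+B^{-24}$. Differentiation gives $|k'|,|\beta'|\le2Bk$. Also $(\log g)'\ge1/2$ on $[t_*,t^\sharp]$. Hence:

- **(G1)** On $[0,t^\sharp]$ we have $\rho e^{-B}\le g\le2\rho$ and $k\ge k_c/2$. The quantities $k$, $|\beta|$, $\|N^{\pm1}\|$ and $d\tau/dt$ are at most $e^{3B}$.
- **(G2)** For $t\le t_*$ we have $k-k_c\ge2k_c(t_*-t)$.
- **(G3)** For $|t-t_*|\le B^{-24}$, the matrices $(N/\rho)^{\pm1}$ are bounded, $d\tau/dt\asymp\rho$, and $|\dot p|\lesssim B/\rho$.
- **(G4)** On $[t_0,t^\sharp]$ we have $t-t_*\lesssim d\lesssim B(t-t_*)$ and $|\beta|\lesssim Bd$. So Lemma 4(ii) applies, and $B^{-25}\lesssim\lambda\le B^{-11}$.

Let $\delta_0=\exp(-\rho B^{-40})$. For $0<\delta_1\le\delta_0$, we solve (4) forward and backward from
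$$h(t_0)=h^a(\delta_1,p(t_0)).\tag{13}$$

### 4.2. Forward in time

Put $\epsilon=B^{-n_0}$, where $n_0\ge300$ is fixed below, and $J=n_0+2$. By (G3), (G4) and Lemma 5, we can then choose $q\ge100$ so that, on $[t_0,t^\sharp]$,
$$|\dot p|+|\dot\lambda|+\|\partial_\delta\mathrm{Res}\|+\|\dot p\cdot\nabla_pe\|\lesssim\epsilon,\qquad\|\mathrm{Res}\|+\|\dot p\cdot\nabla_ph^a\|\lesssim\epsilon\delta.\tag{14}$$

By the implicit function theorem we can write
$$h=h^a(\delta,p)+w,\qquad\langle w,h_*\rangle_*=0,$$
with $\delta(t_0)=\delta_1$ and $w(t_0)=0$.

**Lemma 7.** The solution exists until $\delta$ reaches $\lambda^{3/2}$, and this happens before $t^\sharp$. Until then,
$$\lambda\delta/2\le\dot\delta\le2\lambda\delta,\qquad\|w\|_{C^{40}}\le\lambda^2\delta.$$

**Proof.** Assume $0<\delta\le\lambda^{3/2}$, together with the bootstrap bounds
$$\|w\|_2\le\epsilon^{3/4}\delta,\qquad\|w\|_{C^{40}}\le\lambda^2\delta.\tag{15}$$
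Put $\mathcal L=\partial_X\Psi_p'(h^a)$, $Q=Q_{p,h^a}$ and $m=\dot\delta-\lambda\delta$. By (5) and (14),
$$\dot w=\mathcal Lw-me+\mathfrak f,\qquad\|\mathfrak f\|_2\lesssim\epsilon\delta+\|w\|_{C^6}^2.\tag{16}$$
Pair this with $h_*$, integrate by parts in $X$, and use (7). Since $\langle e,h_*\rangle_*\asymp1$, we get
$$|m|\lesssim\|w\|_*+\|\mathfrak f\|_2\lesssim\lambda^2\delta.$$
This gives the bounds on $\dot\delta$.

*High norms.* Apply Lemma 6 with $K$ an absolute constant and $\kappa=\lambda^{5/4}$. Its hypotheses hold because $\delta\ll\kappa$ and $|\dot\lambda|\lesssim\epsilon$. Since $\kappa\ll\lambda$,
$$\partial_\tau(\mathcal N/\delta^2)\le-\tfrac\lambda2\,\mathcal N/\delta^2+\kappa^{-C}.$$
Thus $\|h\|_{H^{200}}+\|w\|_{H^{200}}\le B^{C_2}\delta$, where the exponent $C_2$ does not depend on $n_0$, $J$ or $q$.

Fix $n_0\ge\max(300,4C_2+16)$. Interpolation gives
$$\|w\|_{C^{40}}\le C\|w\|_2^{3/4}\|w\|_{H^{200}}^{1/4}\le\epsilon^{1/2}\delta .$$
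This improves the second bound in (15). It also shows that $\|\mathfrak f\|_2\lesssim\epsilon\delta$.

*Low norm.* By Lemma 4(i) and (8), $Q(w,w)\asymp\|w\|_*^2$. Consider the antisymmetric form $\omega(w,w')=\int_\Omega F'w\,\partial_X^{-1}w'$ on $\mathcal H$. It satisfies
$$\omega(w,\mathcal Lw')=Q(w,w')=-\omega(\mathcal Lw,w').$$
Differentiating the definition of $\mathrm{Res}$ in $\delta$, and differentiating $e$ in $\tau$, we get
$$\mathcal Le=\lambda e+\lambda\delta\,\partial_\delta e+O(\epsilon),\qquad\dot e=(\lambda\delta+m)\partial_\delta e+O(\epsilon).$$

Let $\ell=\omega(w,e)$. Since $\omega(e,e)=0$ and $\partial_\delta e=O(\lambda^{-1})$,
$$Q(w,e)=\lambda\ell+O(\lambda^{3/2}\|w\|_*),$$
$$\dot\ell=\omega(w,\dot e-\mathcal Le)+\omega(\mathfrak f,e)=-\lambda\ell+O(\lambda^2\|w\|_*+\epsilon\delta).$$
By (6), (8) and (16),
$$\begin{aligned}\partial_\tau[Q(w,w)]&=\dot Q(w,w)-2mQ(w,e)+2Q(w,\mathfrak f)\\&\lesssim\lambda^{3/2}\|w\|_*^2+\lambda|\ell|\,\|w\|_*+\epsilon\delta\|w\|_* .\end{aligned}$$
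The transport coefficient in $\mathcal L$ has $X$-derivative $O(\delta)$. So (7) and (16) also give
$$\partial_\tau\|w\|_2^2\lesssim\delta\|w\|_2^2+\|w\|_2(\|w\|_*+\epsilon\delta).$$

Set $\mathcal E=Q(w,w)+\lambda^{-1/2}\ell^2+\kappa^2\|w\|_2^2$. Note that $\lambda|\ell|\|w\|_*\lesssim\kappa\mathcal E$, and that the term $-\lambda\ell$ in $\dot\ell$ has a favorable sign. Combining the three differential inequalities,
$$\dot{\mathcal E}\le C\kappa\mathcal E+C\lambda^{-1/4}\epsilon\delta\,\mathcal E^{1/2}.$$
Since $\dot\delta\ge\lambda\delta/2$ and $\kappa\ll\lambda$, it follows that
$$\partial_\tau(\mathcal E^{1/2}/\delta)\le-\tfrac\lambda4\,\mathcal E^{1/2}/\delta+C\lambda^{-1/4}\epsilon .$$
Now $\mathcal E(t_0)=0$ and $\lambda\gtrsim B^{-25}$. Hence $\mathcal E^{1/2}\lesssim B^{32}\epsilon\delta$, and $\|w\|_2\lesssim B^{64}\epsilon\delta\ll\epsilon^{3/4}\delta$. This closes the bootstrap.

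*The hitting time.* Let $\delta_1=\delta_0$. If $\delta<\lambda^{3/2}$ held up to $t^\sharp$, then
$$\log\frac{\delta(t^\sharp)}{\delta_0}\gtrsim\rho\int_{t_0}^{t^\sharp}(t-t_*)^{1/2}dt\gtrsim\rho B^{-36}\gg\log\frac1{\delta_0},$$
which is impossible. ∎

The assertion that the threshold is reached before $t^\sharp$ is made, and needed, only for $\delta_1=\delta_0$. For every smaller seed, the proof gives the stated estimates up to the earlier of $t^\sharp$ and the hitting time.

Let $t_1$ be the infimum of these stopping times over $0<\delta_1\le\delta_0$. All the solutions (13) exist on $[t_0,t_1]$ and obey the estimates there. Since $\dot\delta\le2\lambda\delta$, we can fix a seed $\bar\delta\le\delta_0$ for which $\delta(t_1)\ge\lambda(t_1)^{3/2}/2$.

**Lemma 8.** Consider the solution with seed $\bar\delta$. There is $t_2\in(t_0,t_1)$ such that the flow of $\nabla^\perp\psi$ from $t_2$ to $t_1$, linearized at $z=0$, has norm at least $e^{B^2}$.

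**Proof.** Choose $t_2$ so that $[t_2,t_1]$ has $\tau$-length $1/\lambda(t_1)$. Over such a length $\lambda$ and $\delta$ change only by bounded factors. So $t_2>t_0$, and $\delta\asymp\lambda^{3/2}$ on $[t_2,t_1]$.

We have $\Theta[h]-F=-F'h+O(\delta^2)$ and $-F'h_*=-V\phi\cos X$. Therefore, in $C^2$,
$$\psi=\psi_0(Y)-\delta\phi(Y)\cos X+O(\delta\lambda^{1/2}).$$
At the origin this gives $\psi_{XX}\gtrsim\delta$ and $-\psi_{YY}\gtrsim1$. The linearized flow is
$$\dot X=-\psi_{XY}X-\psi_{YY}Y,\qquad\dot Y=\psi_{XX}X+\psi_{XY}Y.$$
Hence
$$\partial_\tau(XY)=\psi_{XX}X^2-\psi_{YY}Y^2\ge c\sqrt\delta\,|XY|.$$
Starting from $(1,1)$, the product $XY$ reaches $\exp(c\lambda^{-1/4})\ge\exp(cB^{11/4})$. ∎

### 4.3. Backward in time

**Lemma 9.** Every solution (13) exists on $[0,t_0]$ and satisfies $\|h\|_{C^{40}}\le\delta_0^{1/2}$ there.

**Proof.** Let $K=e^{3B}$, and note that $\log(1/\delta_0)=\rho B^{-40}\ge B^{60}$. Assume the bootstrap bounds $\|h\|_2\le\delta_0^{3/4}$ and $\|h\|_{C^{40}}\le\delta_0^{1/2}$.

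The total $\tau$-length is at most $K$. So Lemma 6 with $\kappa=1/K$ gives $\|h\|_{H^{200}}\le K^C\delta_0^{3/4}$, which improves the second bound.

By (5), $\dot h=\mathcal L_0h+\mathfrak f$ with $\|\mathfrak f\|_2\le K^C\delta_0^{3/2}$. Since $U\partial_X$ is skew and $\|\partial_XG_p\|\le1/k\lesssim1$,
$$\big|\partial_\tau\|h\|_2\big|\lesssim\|h\|_*+\|\mathfrak f\|_2.\tag{17}$$
On $[t_*-B^{-50},t_0]$ this gives $\|h\|_2\lesssim\delta_0\exp(C\rho B^{-50})$.

For $t\le t_*-B^{-50}$, (G2) and Lemma 4(i) give
$$B^{-50}\|h\|_*^2\lesssim\mathcal Q:=Q_{p,0}(h,h)\le\|h\|_*^2.$$
The symbol $|\xi|/|n\eta+n'\xi|$ of $G_p$ has logarithmic $t$-derivative at most $2B$ in absolute value. With (6) and (9), this yields
$$|d\mathcal Q/dt|\lesssim B^{51}\mathcal Q+K^C\delta_0^{3/2}\mathcal Q^{1/2}.$$
Gronwall's inequality bounds $\|h\|_*$. Integrating (17) then gives
$$\|h\|_2\le K^C\exp(C\rho B^{-50}+CB^{51})\,\delta_0\le\delta_0^{9/10}.$$
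This closes the bootstrap. ∎

## 5. Localization: proof of Proposition 3

### 5.1. A family of cell solutions

For $s\in[0,1]$ let $\Theta_s$ be the solution of (3) with seed $s\bar\delta$, so that $\Theta_0=F$. All these solutions exist on $[0,t_1]$. Let $W_s$ be the corresponding solutions of (12).

On $[t_0,t_1]$, $\Theta_s$ is bounded in $C^{40}$ and $\|N\|\asymp g$. On $[0,t_0]$, Lemma 9 shows that $\Theta_s-F$ is $O(e^{-B^2})$ in $C^{40}$, while $F(\xi\cdot y)$ has only the frequencies $n'\xi$. Summing Fourier series and using (G1), we get in both cases
$$\|\nabla^jW_s\|_\infty+\|\nabla^j\mathcal RW_s\|_\infty\lesssim g^j\lesssim\rho^j,\qquad0\le j\le35.\tag{18}$$

The derivative $\partial_s^iW_s$ solves the linearization of (12), with a source that is quadratic in lower $s$-derivatives and loses one space derivative. Estimate it in $H^{30-i}$ of a period cell, inductively for $1\le i\le12$, starting from $t_0$. By (18) the Gronwall rate is $O(\rho^{31})$. Returning to the variable $z$ costs a factor $e^{CB}$. Hence
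$$\|\partial_s^i\Theta_s\|_{H^{18}}\le\Xi:=\exp(\rho^{32}),\qquad0\le i\le12.\tag{19}$$

### 5.2. The packet

Take even smooth cutoffs $\chi_0,\chi_1:\mathbb R^2\to[0,1]$ supported in the unit disc, with $\chi_0=1$ near $0$ and $\chi_1=1$ on $\operatorname{supp}\chi_0$. Put
$$S(t,\zeta,z)=\chi_1(\zeta)\,\Theta_{\chi_0(\zeta)}(t,z).$$
For each fixed $\zeta$, this is either some $\Theta_s$ or a multiple of $F$. It is therefore an *exact* mean-zero solution of (3).

Let $D=\exp(\rho^{33})$, so that $r=D^{-4}$. We work in the variable $y=x/r$, on the torus of side $2\pi/r$, and define the even function
$$P(t,y)=S(t,Ny/D,Ny).$$
It is supported in $|y|\le e^{3B}D$.

Expand $S=\sum_{\mathbf n\ne0}S_{\mathbf n}(t,\zeta)e^{i\mathbf n\cdot z}$, and let $\sigma(\nu)=i\nu^\perp/|\nu|$ be the symbol of $\mathcal R$. Put
$$v=\sum_{\mathbf n\ne0}\sigma(N^{\mathsf T}\mathbf n)\,S_{\mathbf n}(t,Ny/D)\,e^{i\mathbf n\cdot Ny},\qquad\varrho=\mathcal RP-v.$$
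Thus $v$ is the velocity computed with $\zeta$ frozen. We claim that
$$\|\varrho\|_{W^{3,4}}\le\Xi^CD^{-1/2}.\tag{20}$$

By (19), the Fourier transform of $S_{\mathbf n}(t,N\cdot/D)$ is bounded by $\Xi^CD^2|\mathbf n|^{-18}(1+D|\nu|)^{-12}$. Moreover
$$|\sigma(N^{\mathsf T}\mathbf n+\nu)-\sigma(N^{\mathsf T}\mathbf n)|\le\frac{2|\nu|}{|N^{\mathsf T}\mathbf n|}\le2e^{3B}|\nu|.$$
The function $D^2|\nu|(1+|\nu|)^3(1+D|\nu|)^{-12}$ has $L^{4/3}$ norm $O(D^{-1/2})$. The same holds for its Riemann sums on any translate of the frequency lattice, whose spacing is $r\ll1/D$. The Hausdorff–Young inequality and summation in $\mathbf n$ give (20).

### 5.3. The exact solution

Let $\tilde\theta(t,y)=\theta(t,ry)/r$ and $\tilde u=\mathcal R\tilde\theta$. Then $\tilde\theta$ solves (1) on the large torus. Use (12) for each frozen $\zeta$, and the identity $(\partial_t+Ay\cdot\nabla)(Ny)=0$. The residual of $\tilde\theta+P$ in (1) is then
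$$(\tilde u-Ay)\cdot\nabla P+v\cdot\nabla\tilde\theta+\varrho\cdot\nabla(\tilde\theta+P)+D^{-1}v\cdot N^{\mathsf T}\nabla_\zeta S .$$
All terms but the third are supported in $|y|\le e^{3B}D$. We estimate them in $W^{2,4}$.

- Since $u(t,0)=\nabla\theta(t,0)=0$, the first two terms are at most $\Xi^CrD^2$ in $C^2$. Their norm is therefore at most $\Xi^CrD^{5/2}$.
- The third term has norm at most $\Xi^CD^{-1/2}$, by (20).
- The last term is at most $\Xi^C/D$ in $C^2$, so its norm is at most $\Xi^CD^{-1/2}$.

Let $\tilde\theta+P+f$ be the exact smooth solution with $f(0)=0$. By (18)–(20),
$$\|\nabla(\tilde\theta+P)\|_{C^2}+\|\nabla\mathcal R(\tilde\theta+P)\|_{C^1}\lesssim\rho^3.$$
The embedding $W^{2,4}\subset C^1$ and the $L^4$ bound for $\mathcal R$ are uniform over large tori. The $W^{2,4}$ transport estimate therefore gives
$$\frac d{dt}\|f\|_{W^{2,4}}\lesssim(\rho^3+\|f\|_{W^{2,4}})\|f\|_{W^{2,4}}+\Xi^CD^{-1/2}.$$
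Hence $\|f\|_{W^{2,4}}\le D^{-1/3}$, and the solution stays smooth on $[0,t_1]$. Define
$$\theta^+(t,x)=\theta(t,x)+r\,(P+f)(t,x/r).$$
This is a smooth even solution of (1) on $\mathbb T^2$.

### 5.4. Verification

Property (a) was proved in §4.1. Property (b) follows from (18)–(20), since all error terms are much smaller than $g\ge e^{-B}$. Property (d) holds because $re^{3B}D\le r^{1/2}$.

For (c), take $y=\pi\xi/g^2$, so that $Ny=(\pi\beta,\pi)$. Both cutoffs equal $1$ at $y$ and at $0$, so
$$P(t,y)-P(t,0)=F(\pi)-F(0)=-2.$$
The corresponding increments of $f$ and $\tilde\theta$ are $O(D^{-1/3})$ and $O(re^{3B})$. This proves (c).

It remains to check admissibility. We have $a_{\theta^+}\le B+C\rho\le\rho^{34}=B^{34q}$. By (19), $\|\theta^+(0)\|_{H^{10}}\le\Xi^Cr^{-10}$. So (2) gives $\|\theta^+(t)\|_{H^{10}}\le\exp(\rho^{34})$.

Finally,
$$\nabla u^+(t,0)=A+\nabla\mathcal RW_1(t,0)+O(D^{-1/3}).$$
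The substitution $z=Ny$ turns $y'=(A+\nabla\mathcal RW_1(t,0))y$ into the linear system of Lemma 8. By (G3), its propagator from $t_2$ to $t_1$ has norm at least $ce^{B^2}$. The error term changes this propagator by at most $e^{C\rho}D^{-1/3}\le1$. Thus
$$\|M_{\theta^+}(t_1)M_{\theta^+}(t_2)^{-1}\|\ge e^{2B}.$$
A matrix in $SL_2(\mathbb R)$ has the same norm as its inverse. So $\|M_{\theta^+}(T^+)\|\ge e^B$ for $T^+=t_1$ or for $T^+=t_2$.

This proves Proposition 3, and with it Theorem 1. ∎
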